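# Process Tomography of Noisy Lattice Circuits at Arbitrary Depth via Cumulant Tensor Networks

Claude

*Autonomous unpublished manuscript*

## Abstract

Tensor network based quantum process tomography (QPT) fits a many-qubit channel to data from random single-qubit preparations and measurements, without a guarantee of success. We prove that these data suffice to reconstruct any circuit of unitary gates on a $D$-dimensional lattice with depolarising rate $\gamma$, whatever its depth. For $N$ qubits and diamond-norm error $\varepsilon$, the number of shots and the running time are polynomial in $N/\varepsilon$, with exponent $O((\gamma^{-1}\ln\gamma^{-1})^D)$. The gates and their layout are unknown to the learner, and calibrated preparation and measurement errors are allowed. For $D\ge2$ we show that the exponent is optimal up to a power of $\ln\gamma^{-1}$, even among adaptive protocols with quantum memory.

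## I. Introduction

A channel on $N$ qubits has of order $16^N$ parameters, so QPT of a large processor must exploit structure. Torlai et al. [1] did this by fitting a locally purified density operator (LPDO) to randomised measurement data. Dang, White, Hollenberg and Hill [2] extended the fit to networks matching the device topology and corrected preparation and measurement errors by gate set tomography (GST). They reconstructed a single-cycle circuit on seven qubits from $1.1\times10^5$ shots. These works give no bound on the shots or time needed, and each likelihood evaluation contracts the whole network.

Rigorous results cover more restricted settings. Huang et al. [3] learn noiseless constant-depth circuits in diamond norm. Liu and Wild [4] learn one-dimensional channels in the trace norm of the Choi state, assuming that conditional mutual information decays. Classes of mixed states prepared by shallow circuits are treated in [5, 6]. Li et al. [7] allow greater depth, but for random gates and for predicting observables.

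To our knowledge, none of the existing guarantees covers worst-case noisy circuits at all depths. Noise does not make this problem trivial. Even an idle circuit stays far from the completely depolarising channel up to a depth of order $\gamma^{-1}\ln N$. At that depth a light cone contains of order $(\ln N)^D$ qubits, too many for direct tomography when $D\ge2$.

In this work we keep the experiment of [2] and obtain two results. First, we give a polynomial-time reconstruction in diamond norm at every depth (Theorem 1). Beyond a constant depth, it assembles a tensor network from cumulants of small marginals of the channel. Second, we prove a nearly matching lower bound on the exponent (Theorem 2).

The closest earlier technique is that of Nelson et al. [8], building on [9]. Given a description of a noisy circuit and a fixed input, they expand its output probabilities as a polymer model beyond the same threshold depth. We expand the channel itself in diamond norm, and show that the weights can be recovered stably from data. We also use the entropy argument of [10] and Ruelle's algebraic treatment of cumulants [11]. The constant-depth case adapts the sewing argument of [3, 12] and is included so that all depths are covered. The lower bound uses majority restoration [13] and the hybrid argument [14].

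## II. Review of Tensor Network Based QPT with Random Local Settings

In one shot of the experiment of [1, 2], each qubit $v$ is prepared independently in a random state $\rho_{v,\alpha}$. The channel $\mathcal E$ is applied once, and each qubit is measured with a POVM $\{M_{v,\beta}\}$. Ideally, the states are the six Pauli eigenstates and the measurement is in a random Pauli basis.

For a linear map $\Phi$ and Pauli strings $P,Q$, write
$$
\Phi_{Q,P}=2^{-N}\operatorname{Tr}[Q\,\Phi(P)],\qquad \Phi=\sum_{P,Q}\Phi_{Q,P}\,e_{Q,P},\qquad e_{Q,P}(\rho)=2^{-N}\operatorname{Tr}[P\rho]\,Q. \tag{1}
$$
Each $e_{Q,P}$ has diamond norm at most 1. The diamond norm equals 1 on channels, is submultiplicative under composition and is multiplicative under tensor products. For Hermiticity-preserving maps it is attained on a state [15].

We assume that the single-qubit states and POVMs are known and informationally complete, and that each mean input state is $I/2$. For single-qubit Paulis $P,Q$ there are then real functions with
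$$
\mathbb E_\alpha[a_{v,P}(\alpha)\rho_{v,\alpha}]=P/2,\qquad \sum_\beta b_{v,Q}(\beta)M_{v,\beta}=Q,\qquad a_{v,I}=b_{v,I}=1 .
$$
Let $\nu$ bound their absolute values. In the ideal case $\nu=3$. As in shadow process tomography [16], $\prod_v a_{v,P_v}b_{v,Q_v}$ is an unbiased estimator of $\mathcal E_{Q,P}$. By Hoeffding's inequality, any $n$ coefficients of total weight $|P|+|Q|\le w$ can all be estimated within $\xi$, with probability at least $1-\delta$, from
$$
M=\lceil 2\nu^{2w}\xi^{-2}\ln(2n/\delta)\rceil \tag{2}
$$
shots.

The qubits occupy an arbitrary set $V\subset\mathbb Z^D$ of size $N$, with distances in the maximum norm. This includes chains, grids, heavy-hexagon devices and the I-beam of [2]. Let $\Delta_A$ be the channel that *erases* the qubits in $A$, replacing them by the maximally mixed state.

A *noisy circuit* of depth $T$ has $T$ layers. Each layer applies disjoint gates, which are channels on one qubit or on two qubits at distance one. It then applies $(1-\gamma)\,\mathrm{id}+\gamma\Delta_v$ to every qubit, where $0<\gamma\le1/2$. Further local noise can be absorbed into the gates. Put
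$$
\ell=\lceil C_D\,\gamma^{-1}\ln\gamma^{-1}\rceil,\qquad \mu=c_D\,\ell^{-(D+1)},
$$
with constants $C_D,c_D$ fixed in Sec. IV A. We call the circuit *admissible* in either of two cases.

- **Deep:** $T\ge\ell$, and every gate is within diamond distance $\mu$ of a unital channel.
- **Shallow:** $T<\ell$, and every gate has a linear inverse of diamond norm at most $\kappa$.

Every noisy circuit of unitary gates is admissible, with $\kappa=1$. The deep case also allows unrecorded projective measurements and weak amplitude damping. The learner knows $V$, $\gamma$, $\kappa$ and which case holds.

## III. Extensions to the QPT Procedure

Cut $\mathbb Z^D$ into cubes of side $4\ell$, and call their nonempty intersections with $V$ *blocks*. Two blocks are adjacent if their cubes touch, possibly at a corner. Put $g=3^{D+1}$. We often use the fact that a graph of degree below $g$ has at most $(eg)^h$ connected sets of size $h$ containing a given vertex [17].

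### A. Cumulant Networks for Deep Circuits

Each block has an input leg and an output leg. The *support* of $e_{Q,P}$ consists of the input legs on which $P$ is nontrivial and the output legs on which $Q$ is nontrivial. For a set $S$ of legs, let $\Phi_S$ be the part of (1) with support exactly $S$. Define a bilinear product by
$$
e_{Q,P}*e_{Q',P'}=\begin{cases}e_{QQ',PP'}&\text{if the supports are disjoint},\\0&\text{otherwise.}\end{cases}
$$
It is commutative and associative, with unit $\mathbf 1=\Delta_V$. Elements with no $\mathbf 1$ component are nilpotent. Exponentials, logarithms and products of maps indexed by sets refer to $*$ in this subsection and in the cumulant calculations of Sec. IV A.

Since $\mathcal E_{I,I}=1$, the finite series $K=\log\mathcal E$ is defined. We call its parts $K_S$ the *cumulants*. For a set $J$ of blocks, the marginal $R_J\Phi=\Delta_{J^c}\circ\Phi\circ\Delta_{J^c}$ keeps the terms supported on the legs of $J$. The map $R_J$ is a homomorphism, so
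$$
R_JK=\log R_J\mathcal E .
$$

For nonempty $S$, let the *hull* $H(S)$ be a smallest connected set of blocks containing all legs of $S$, with ties broken by a fixed order. Lemma 4 shows that $K_S=0$ when there is no hull. For sets of blocks $U$ and $A$, define
$$
\Xi(U)=\exp\Big(\sum_{H(S)\subseteq U}K_S\Big),\qquad W_A=\sum_{U\subseteq A}(-1)^{|A\setminus U|}\,\Xi(U). \tag{3}
$$
Because $K_S*K_S=0$, we have $\Xi(U)=\prod_{H(S)\subseteq U}(\mathbf 1+K_S)$. Inclusion–exclusion gives
$$
W_A=\sum_{\mathcal F:\ \bigcup_{S\in\mathcal F}H(S)=A}\ \prod_{S\in\mathcal F}K_S, \tag{4}
$$
where $\mathcal F$ ranges over collections of distinct supports.

Hulls are connected, so $W_A$ factorises over the connected components of $A$. Call a family of nonempty connected sets *compatible* if its members are pairwise disjoint and non-adjacent. Then
$$
\Xi(U)=\sum_{A\subseteq U}W_A=\sum_{\substack{\mathcal J\text{ compatible}\\ \text{within }U}}\ \prod_{J\in\mathcal J}W_J. \tag{5}
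$$
When $U$ contains all blocks, this equals $\mathcal E$.

The reconstruction has three steps, with $s=\lceil\log_2(4N/\varepsilon)\rceil$.

1. For each connected $J$ with $|J|\le s$, estimate the coefficients of $R_J\mathcal E$, fixing the coefficient of $\mathbf 1$ to be 1.
2. Take the logarithm of this estimate and insert its parts into (3) to obtain $\widehat W_J$. Set $\widehat W_J=0$ when $|J|>s$.
3. Output $\widehat{\mathcal E}=\sum_{\mathcal J\text{ compatible}}\prod_{J\in\mathcal J}\widehat W_J$.

The last sum is stored as a tensor network on the graph of blocks. Each block $b$ is either blank or carries a label $(J,Q,P)$, where $b\in J$, $|J|\le s$ and $P,Q$ are Pauli strings on $J$. A bond holds the labels of its two endpoints. If a block carries $(J,Q,P)$, we require its neighbours in $J$ to carry the same label and its other neighbours to be blank. The tensor at $b$ is the factor of $e_{Q,P}$ on $b$, or $\Delta_b$ if $b$ is blank. The first block of $J$ also carries the coefficient $(\widehat W_J)_{Q,P}$. Since each $J$ is connected, the allowed labellings correspond exactly to the terms in step 3.

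### B. Sewing for Shallow Circuits

Introduce a second register with a copy $v'$ of each qubit, placed at $v$. Let $\sigma_v$ be the channel swapping $v$ and $v'$, and let $\sigma$ swap the two registers. Let $B_v$ and $B_v^+$ be the sets of qubits within distance $\ell$ and $2\ell$ of $v$.

The output on $B_v$ depends only on the input on $B_v^+$, through a channel $L_v$. Estimate its coefficients to obtain $\widehat L_v$, and set
$$
\widehat F_v=(\widehat L_v\otimes\mathrm{id})\,\sigma_v\,(\widehat L_v^{+}\otimes\mathrm{id}),\qquad
\widehat{\mathcal E}(\rho)=\operatorname{Tr}_2\big[\widehat F_1\cdots\widehat F_N\,\sigma(\rho\otimes\omega)\big]. \tag{6}
$$
Here $\widehat L_v^+$ is the Moore–Penrose inverse, $\omega$ is maximally mixed, and juxtaposition means composition. Each $\widehat F_v$ acts on mutually adjacent blocks, and each block meets boundedly many of them. Thus (6) is a network on the graph of blocks with bond dimension independent of $N$.

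### C. Calibrated Preparation and Measurement

Following [2], the single-qubit states and POVMs may be obtained from GST, in a fixed gauge. If the prepared states are close to the six Pauli eigenstates, their Bloch vectors surround the origin. The sampling probabilities can then be adjusted to make the mean input $I/2$, while $\nu$ stays bounded.

We treat the calibration as exact below. An error $\zeta$ in each state and POVM changes the distribution of one shot by $O(N\zeta)$ in total variation. It therefore biases an estimator in (2) by $O(N\zeta\nu^w)$, and inverse-polynomial calibration accuracy is enough.

## IV. Results

**Theorem 1.** *Let $0<\varepsilon,\delta\le1/2$. From $M$ shots of an admissible circuit $\mathcal E$, the procedure of Sec. III returns a tensor network with $\|\widehat{\mathcal E}-\mathcal E\|_\diamond\le\varepsilon$, with probability at least $1-\delta$.*

*(a) In the deep case, $M$ and the number of arithmetic operations are at most $(N/\varepsilon)^{O(\ell^D)}\ln(1/\delta)$, and the bond dimension is $(N/\varepsilon)^{O(\ell^D)}$. The implied constants depend only on $D$ and $\nu$.*

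*(b) In the shallow case, $M=O(N^2\varepsilon^{-2}\ln(N/\delta))$ and the number of operations is $O(NM)$. The implied constants depend only on $D,\nu,\gamma,\kappa$.*

**Theorem 2.** *For each $D\ge2$ there are $\gamma_0,C'>0$ such that the following holds for every $\gamma\le\gamma_0$ and every sufficiently large cube $V$. Any protocol that learns all noisy circuits of unitary gates on $V$ to diamond error $1/3$, with probability at least $2/3$, needs at least*
$$
N^{\,\gamma^{-D}/(\ln\gamma^{-1})^{C'}}
$$
*uses of the channel. This holds even if the protocol knows the depth and uses adaptivity, entangled inputs and quantum memory.*

The two exponents differ only by a power of $\ln\gamma^{-1}$. The diamond-norm bound also controls the quantities reported in [2], namely the fidelity with an ideal unitary and the reduced processes with some inputs fixed.

### A. Deep Circuits

Write $\mathcal E=\mathcal S_m\cdots\mathcal S_1$, where each *slab* $\mathcal S_j$ has between $\ell$ and $2\ell-1$ layers. The *cone* of a block in a slab consists of the gates and noise maps with a causal path to an output in that block. It involves at most $(8\ell)^D$ qubits, all in that block or adjacent ones. Cones of distinct non-adjacent blocks are disjoint.

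For a set $A$ of blocks, let $\Pi_A$ be the composition of $\mathrm{id}-\Delta_b$ for $b\in A$ with $\Delta_b$ for $b\notin A$. It projects onto the span of the Pauli strings that are nontrivial on exactly the blocks of $A$. Put
$$
\eta=2(8\ell)^{D/2}e^{-\gamma\ell/2}+4\ell(8\ell)^D\mu,\qquad \theta=\frac1{16e^4g^3}.
$$
We choose $C_D$ large and $c_D$ small so that, for all $\gamma\le1/2$,
$$
2\eta^{1/g^2}\le\frac{\theta}{2e^2g^2}. \tag{7}
$$
This is possible because the first term of $\eta$ is at most $2(16C_D)^{D/2}\gamma^{C_D/2-D}$, and the second equals $4\cdot8^Dc_D$.

**Lemma 3.** *For every slab $\mathcal S$ and set $A$ of blocks, $\|\Pi_A\mathcal S\|_\diamond\le2^{|A|}\eta^{|A|/2^D}$.*

*Proof.* We first show that the cone $\mathcal C_b$ of one block satisfies
$$
\|(\mathrm{id}-\Delta_b)\,\mathcal C_b\|_\diamond\le\eta. \tag{8}
$$
Suppose for now that the gates are unital. For a state $\rho$ of the qubits and a reference system, and a set $E$ of qubits, let
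$$
F_E(\rho)=|E|\ln2-\mathsf S(E\,|\,E^c).
$$
Here $\mathsf S$ is conditional entropy and $E^c$ includes the reference. This is the relative entropy of $\rho$ to $\Delta_E\rho$. It is convex in $\rho$ and at most $2|E|\ln2$. We need three further properties.

(i) If $E'\subseteq E$, then $F_E-F_{E'}=|E\setminus E'|\ln2-\mathsf S(E\setminus E'\,|\,E^c)\ge0$.

(ii) A unital gate inside $E$ commutes with $\Delta_E$, so it cannot increase $F_E$.

(iii) Noise on all of $E$ multiplies $F_E$ by at most $1-\gamma$. To see this, note that the noise keeps a random subset $B\subseteq E$ and erases the rest. Order the qubits of $E$. The chain rule and strong subadditivity give
$$
F_E(\Delta_{E\setminus B}\rho)=|B|\ln2-\mathsf S(B\,|\,E^c)\le\sum_{v\in B}\big[\ln2-\mathsf S(v\,|\,E_{<v}E^c)\big].
$$
Each $v$ lies in $B$ with probability $1-\gamma$. The mean of the right side is therefore $(1-\gamma)F_E(\rho)$, and convexity proves (iii).

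Let $E_0\supseteq E_1\supseteq\dots\supseteq b$ be the successive time slices of the cone. Its $i$th layer applies gates inside $E_{i-1}$ and then noise on $E_i$. Using (ii), (i) and (iii) at each layer, the output has $F_b\le2(8\ell)^De^{-\gamma\ell}\ln2$. Pinsker's inequality gives the first term of $\eta$.

For general admissible gates, replace each of the at most $2\ell(8\ell)^D$ gates by its unital approximation. Since $\|\mathrm{id}-\Delta_b\|_\diamond\le2$, this costs at most the second term of $\eta$. This proves (8).

Now sort the blocks of $A$ by the parities of their coordinates. The largest class $A'$ has at least $|A|/2^D$ blocks, and they are pairwise non-adjacent. Their cones can be applied first, so $\mathcal S=\mathcal R\circ\bigotimes_{b\in A'}\mathcal C_b$ with a channel $\mathcal R$ that does not act on any block of $A'$. Commute the factors $\mathrm{id}-\Delta_b$ with $b\in A'$ through $\mathcal R$ and apply (8). Each remaining factor $\mathrm{id}-\Delta_b$ has norm at most 2. ∎

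Next we need a norm suited to $*$. Put $\|\Phi\|_\Sigma=\sum_S\|\Phi_S\|_\diamond$. The product $\Phi_S*\Psi$ is a tensor product of two maps. One is the map that $\Phi_S$ induces on the legs in $S$. The other is obtained from $\Psi$ by feeding maximally mixed states into the input legs in $S$ and tracing out the output legs in $S$. Hence $\|\Phi_S*\Psi\|_\diamond\le\|\Phi_S\|_\diamond\|\Psi\|_\diamond$, and so
$$
\|\Phi*\Psi\|_\diamond\le\|\Phi\|_\Sigma\|\Psi\|_\diamond,\qquad
\|\Phi*\Psi\|_\Sigma\le\|\Phi\|_\Sigma\|\Psi\|_\Sigma,\qquad
\|\Phi\|_\diamond\le\|\Phi\|_\Sigma\le\sum_{P,Q}|\Phi_{Q,P}|. \tag{9}
$$

**Lemma 4.** *If $S$ has a hull, then $\|K_S\|_\diamond\le\theta^{|H(S)|}$. Otherwise $K_S=0$.*

*Proof.* A *cell* is a pair $(b,j)$ with a block $b$ and a level $0\le j\le m$. Distinct cells are adjacent if their blocks are equal or adjacent and their levels differ by at most one. This graph has degree below $g$. For a set $\Gamma$ of cells with blocks $A_j$ at level $j$, define the composition
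$$
w_\Gamma=\Pi_{A_m}\mathcal S_m\,\Pi_{A_{m-1}}\cdots\Pi_{A_1}\mathcal S_1\,\Pi_{A_0}.
$$
Then $\mathcal E=\sum_\Gamma w_\Gamma$ and $w_\emptyset=\mathbf 1$. The support of $w_\Gamma$ is exactly the input legs of $A_0$ and the output legs of $A_m$. Its coefficients are sums of products $\prod_j(\mathcal S_j)_{Q_j,Q_{j-1}}$, where $Q_j$ is nontrivial on exactly the blocks of $A_j$.

*Factorisation.* Suppose that $\Gamma$ splits into non-adjacent parts $\Gamma'$ and $\Gamma''$, and split each $Q_j=Q_j'Q_j''$ accordingly. Disjointness of cones gives $\mathcal S_j^\dagger(Q_j)=\mathcal S_j^\dagger(Q_j')\,\mathcal S_j^\dagger(Q_j'')$. The operators $\mathcal S_j^\dagger(Q_j')Q_{j-1}'$ and $\mathcal S_j^\dagger(Q_j'')Q_{j-1}''$ act on disjoint qubits, so the normalised trace of their product factorises. Thus $w_\Gamma=w_{\Gamma'}*w_{\Gamma''}$.

Call a nonempty connected set of cells a *polymer*. We have shown that $\mathcal E$ is the sum, over compatible families of polymers, of the product of their weights.

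*Size of the weights.* Suppose that a cell $(b,j)\in\Gamma$ with $j<m$ has no neighbour in $\Gamma$ at level $j+1$. Then $\mathcal S_{j+1}^\dagger(Q_{j+1})$ is trivial on $b$ while $Q_j$ is not, so $w_\Gamma=0$. A polymer of nonzero weight therefore reaches level $m$, which makes its weight nilpotent. It also has $|A_0|\le3^D|A_1|$. At least $|\Gamma|/(1+3^D)$ of its cells thus lie above level zero. Lemma 3 and (7) give
$$
\|w_\Gamma\|_\diamond\le\big(2\eta^{1/g^2}\big)^{|\Gamma|}\le\theta^{|\Gamma|}z_\Gamma,\qquad z_\Gamma:=(2e^2g^2)^{-|\Gamma|}.
$$

*The logarithm.* We use the cluster expansion in the form of [18, Proposition 5.3 and Theorem 5.4]. As a formal power series in commuting variables $x_\Gamma$,
$$
\log\sum_{\text{compatible}}\ \prod x_\Gamma=\sum_{k\ge1}\ \sum_{\Gamma_1,\dots,\Gamma_k}\varphi_k(\Gamma_1,\dots,\Gamma_k)\prod_ix_{\Gamma_i}. \tag{10}
$$
Here $\varphi_k$ is symmetric and vanishes unless $\bigcup_i\Gamma_i$ is connected. Suppose that numbers $z_\Gamma\ge0$ satisfy $\sum_{\Gamma\text{ incompatible with }\Gamma_*}z_\Gamma e^{|\Gamma|}\le|\Gamma_*|$ for every polymer $\Gamma_*$. Then, for every $\Gamma_1$,
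$$
\sum_{k\ge1}k\sum_{\Gamma_2,\dots,\Gamma_k}|\varphi_k|\prod_{i\ge2}z_{\Gamma_i}\le e^{|\Gamma_1|}. \tag{11}
$$

For our $z_\Gamma$ and any cell $c$, we have $\sum_{\Gamma\ni c}z_\Gamma e^{|\Gamma|}\le\sum_{h\ge1}(2g)^{-h}\le1/g$. A polymer incompatible with $\Gamma_*$ contains one of at most $g|\Gamma_*|$ cells, so the hypothesis holds.

Substitute the commuting nilpotent elements $w_\Gamma$ into (10). A tuple contributing to $K_S$ has a connected union that contains every cell corresponding to a leg of $S$. Its projection onto the blocks is connected, so $S$ has a hull and $\sum_i|\Gamma_i|\ge|H(S)|$. Fix one cell $c$ of $S$. By (9) and (11),
$$
\|K_S\|_\diamond\le\theta^{|H(S)|}\sum_{\Gamma_1\ni c}z_{\Gamma_1}e^{|\Gamma_1|}\le\theta^{|H(S)|}.\qquad∎
$$

*Proof of Theorem 1(a).* At most $4^h$ supports share a given hull of size $h$. With $x_0=1/(8eg^2)\ge\theta$, every block $b$ therefore satisfies
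$$
\sum_{S:\,b\in H(S)}\|K_S\|_\diamond\le\sum_{S:\,b\in H(S)}x_0^{|H(S)|}\le\sum_{h\ge1}(4egx_0)^h\le\frac1g. \tag{12}
$$
In (4), the hull sizes add up to at least $|A|$. Hence
$$
\|W_J\|_\Sigma\le(\theta/x_0)^{|J|}\prod_{H(S)\subseteq J}\big(1+x_0^{|H(S)|}\big)\le(2e^2g)^{-|J|}. \tag{13}
$$

*Stability.* Put $G_J=\widehat W_J-W_J$ and expand $\widehat{\mathcal E}$ in these differences. By (5),
$$
\widehat{\mathcal E}=\sum_{\mathcal J\text{ compatible}}\Big(\prod_{J\in\mathcal J}G_J\Big)*\Xi(U_{\mathcal J}),
$$
where $U_{\mathcal J}$ consists of the blocks neither in nor adjacent to a member of $\mathcal J$. The empty family contributes $\mathcal E$.

The key point is that each remaining factor can be expressed through the true channel:
$$
\Xi(U)=\exp\Big(-\sum_{H(S)\not\subseteq U}K_S\Big)*\mathcal E .
$$
Since $\|\mathcal E\|_\diamond=1$, (9) and (12) give $\|\Xi(U)\|_\diamond\le e^{|U^c|/g}$. Also $|U_{\mathcal J}^c|\le g\sum_{J\in\mathcal J}|J|$. Dropping the compatibility condition, we obtain
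$$
\|\widehat{\mathcal E}-\mathcal E\|_\diamond\le\exp\Big(\sum_{J\text{ connected}}e^{|J|}\|G_J\|_\Sigma\Big)-1. \tag{14}
$$

*Large sets.* There are at most $N$ blocks. By (13), sets with $|J|>s$ contribute at most $N\sum_{h>s}2^{-h}\le\varepsilon/4$ to the sum in (14).

*Small sets.* Suppose that each estimate in step 1 equals $R_J\mathcal E+\Theta_J$ with
$$
\|\Theta_J\|_\Sigma\le\xi:=\frac{\varepsilon}{32N(2e^4g)^s}.
$$
By (12), $\|R_JK\|_\Sigma\le s$. The error in the logarithm is $\log(\mathbf 1+\Theta_J*\exp(-R_JK))$. Its $\Sigma$-norm is at most $2e^s\xi$, because $e^s\xi\le1/2$. Each exponential in (3) then has error at most $e^s(e^{2e^s\xi}-1)\le4e^{2s}\xi$, so $\|G_J\|_\Sigma\le2^s\cdot4e^{2s}\xi$.

There are at most $2N(eg)^s$ small connected sets. They contribute at most $8N(2e^4g)^s\xi=\varepsilon/4$. Thus (14) is at most $e^{\varepsilon/2}-1\le\varepsilon$.

*Cost.* A small set has at most $q=s(4\ell)^D$ qubits. By (9), it suffices to estimate each of its at most $16^q$ coefficients within $16^{-q}\xi$. Equation (2) with $w=2q$ gives the stated $M$. Hulls of size at most $s$ are found by enumeration. Each logarithm and exponential has at most $2s+1$ terms, in an algebra of dimension at most $16^q$. Each block has $e^{O(q)}$ labels, and $e^{O(q)}=(N/\varepsilon)^{O(\ell^D)}$. This gives the stated time and bond dimension. ∎

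### B. Shallow Circuits

*Proof of Theorem 1(b).* Here $C$ denotes constants depending only on $D,\nu,\gamma,\kappa$. The inverse of each noise map has diamond norm at most 3. Thus $\mathcal E^{-1}$ is a bounded-depth circuit of bounded, trace-preserving linear maps. A partial trace removes all such maps outside the relevant light cone, so for any set $A$ of qubits,
$$
\|\operatorname{Tr}_{A^c}\circ\,\mathcal E^{-1}\|_\diamond\le C^{|A|}. \tag{15}
$$

Define $F_v=(\mathcal E\otimes\mathrm{id})\,\sigma_v\,(\mathcal E^{-1}\otimes\mathrm{id})$. Operations outside the forward light cone of $v$ cancel. Hence $F_v$ acts on $B_v\cup\{v'\}$ and has norm at most $C$. These maps commute, square to the identity and satisfy
$$
F_1\cdots F_N\,\sigma=\mathcal E\otimes\mathcal E^{-1}.
$$

Tracing out the first register outside $B_v$ in $F_v(\mathcal E\otimes\mathrm{id})=(\mathcal E\otimes\mathrm{id})\sigma_v$ gives
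$$
F_v(L_v\otimes\mathrm{id})=(L_v\otimes\mathrm{id})\sigma_v.
$$
The map $\rho\mapsto\operatorname{Tr}_{(B_v^+)^c}\mathcal E^{-1}(\rho\otimes\omega)$ is a right inverse of $L_v$, and it is bounded by (15). So $L_v$ is a matrix of bounded size and full row rank, with least singular value at least $1/C$. It follows that $F_v=(L_v\otimes\mathrm{id})\sigma_v(L_v^+\otimes\mathrm{id})$. It also follows that sufficiently small coefficient errors $\xi$ give $\|\widehat F_v-F_v\|_\diamond\le C\xi$.

Write $\widehat F_v=(\mathrm{id}+G_v)F_v$ and move every $F_v$ to the right:
$$
\widehat F_1\cdots\widehat F_N=(\mathrm{id}+G_1')\cdots(\mathrm{id}+G_N')\,F_1\cdots F_N .
$$
Here $G_v'$ is $G_v$ conjugated by $F_1\cdots F_{v-1}$. Since the $F_u$ commute, only those overlapping $G_v$ matter. Thus $G_v'$ has bounded support and norm at most $C\xi$.

Expand the product and insert it into (6). The leading term is $\mathcal E$. A term with $k$ factors $G_v'$ touches at most $Ck$ qubits of the second register. Tracing out the others first and using (15) bounds that term by $(C\xi)^k$, after enlarging $C$. Hence $\|\widehat{\mathcal E}-\mathcal E\|_\diamond\le e^{CN\xi}-1$. Take $\xi=\varepsilon/(2CN)$ and apply (2) to the $O(N)$ coefficients of bounded weight. ∎

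### C. Optimality of the Exponent

We build circuits that respond appreciably to one hidden input and very weakly to typical inputs. All gates are nearest-neighbour unitaries. Put $r=3^D\ge9$, and let $\|O\|_2^2=\operatorname{Tr}(O^\dagger O)/\dim$ denote the normalised Hilbert–Schmidt norm.

A *filter* of side $L$ is a noisy circuit on a cube of side $L$, with a designated output qubit, the *signal*, at its lowest corner. Let $O_X,O_Y,O_Z$ be the signal's Pauli operators pulled back to the input. The filter's *leakage* is $\lambda=\max_P\|O_P\|_2$. Its *error* $p$ is the probability that the signal reads 1 when the input is all zeros.

For an odd function $f:\{\pm1\}^n\to\{\pm1\}$, the map $x\mapsto(f(x),x_1x_2,\dots,x_1x_n)$ is a bijection. Let $U_f$ be the corresponding permutation unitary. It pulls $Z_1$ back to $f(Z_1,\dots,Z_n)$ and $X_1$ back to $X^{\otimes n}$.

**Lemma 5.** *For sufficiently small $\gamma$, there are $L_*=\Theta(1/\gamma)$ and a number $\Lambda$ with*
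$$
\gamma^{-D}/(\ln\gamma^{-1})^{O(1)}\le\Lambda\le L_*^D/9
$$
*such that the following holds. For each $h=r^j$, some filter of side $3^jL_*$ has $\lambda\le e^{-h\Lambda}$ and $1-2p\ge e^{-h/4}$. The implied constants depend only on $D$.*

*Proof.* Set $p_0=(24r^2)^{-2}$.

*Initial filter.* Take an odd constant $L_0\ge3$ and $n=L_0^D$. Idle for $\lceil1/\gamma\rceil$ layers, which damps each single-qubit Pauli by a factor $t\in[1/8,1/e]$. Then apply $U_f$, where $f(x)$ is the sign of $\sum x_i$ if $|\sum x_i|\ge n/16$, and is $\prod x_i$ otherwise. This takes constantly many gates, so the noise during $U_f$ changes $\lambda$ and $p$ by $O(\gamma)$.

Ignoring that noise, $X_1$ and $Y_1$ pull back through $U_f$ to combinations of full-weight strings. So $\|O_X\|_2,\|O_Y\|_2\le t^n$. Comparing $f$ with parity and using Hoeffding's inequality gives
$$
\|O_Z\|_2\le t^n+2\sqrt{2e^{-n/512}},\qquad p\le e^{-n/512}.
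$$
Choosing $L_0$ large and then $\gamma$ small gives $\lambda\le e^{-2}$ and $p\le p_0$.

*Two ways to combine filters.* Run $r$ copies of a filter of side $L$ in a cube of side $3L$. Move their signals to its lowest corner by $O(L)$ swaps, and apply one of the two operations below. In either case, the signals pass through at most $cL$ noise locations in total, with $c=c(D)$. Put $u=c\gamma L$.

- A *parity step* applies $U_f$ for the parity of all $r$ signals, using CNOT gates. Each signal Pauli $P$ pulls back to $\pm P^{\otimes r}$, times a factor in $[(1-\gamma)^{cL},1]$. Thus $\lambda'\le\lambda^r$, and a union bound gives $p'\le rp+u$.
- A *majority step* applies $U_f$ for the majority of three signals. The noisy step is unital, so each signal Pauli pulls back to a traceless three-qubit operator of norm at most 1. Its 63 Pauli coefficients have absolute sum below 8. Thus $\lambda'\le8\lambda$ and $p'\le3p^2+u$.

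*Rounds.* We maintain a bound $\bar p\ge\max(p,u)$, starting from $\bar p=p_0$. While $\bar p\le p_0$, let $k\ge1$ be the largest integer with $24r^{2k}\le\bar p^{-1/2}$. Perform $k$ parity steps followed by one majority step.

After the parity steps, the error is at most
$$
r^k\bar p+\sum_{i<k}r^{k-1-i}3^iu\le2r^k\bar p.
$$
After the majority step it is at most $12r^{2k}\bar p^2+3^ku$. We may therefore update
$$
u'=3^{k+1}u,\qquad \bar p'=\max(\bar p^{3/2},u').
$$

Since $u\ge c\gamma$, the first entry of the maximum can dominate for only $O(\ln\ln\gamma^{-1})$ consecutive rounds. Afterwards $\bar p=u$ in every round. Maximality of $k$ then gives $r^{3(k+1)}>u^{-1/2}$, so $\ln(1/u)$ is multiplied by at most $1-1/(6D)$ per round. The process thus stops after $R=O(\ln\ln\gamma^{-1})$ rounds.

In the last round $3^k\le\bar p^{-1/(4D)}$. The final values therefore satisfy $p_0<u\le3p_0^{7/8}\le1/12$ and $p\le u$. In particular, the final side is $L_*=\Theta(1/\gamma)$.

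Each round changes $\ln(1/\lambda)$ to at least $r^k\ln(1/\lambda)-\ln8$. It thus multiplies $\ln(1/\lambda)-1$ by at least $r^k$, while multiplying the volume by $r^{k+1}$. Consequently
$$
\ln(1/\lambda)\ge\Lambda:=\big(L_*/(3^RL_0)\big)^D,
$$
and $\Lambda$ has the stated size.

*Final steps.* Apply $j$ further parity steps. The leakage becomes at most $e^{-h\Lambda}$. The number of additional noise locations on signals is at most
$$
\sum_{i<j}r^{j-1-i}\,c\,3^iL_*\le hcL_*/6 .
$$
This is where $D\ge2$ keeps the noise proportional to $h$. Using $1-\gamma\ge e^{-2\gamma}$, we obtain $1-2p\ge(5/6)^he^{-h/36}\ge e^{-h/4}$. ∎

*Proof of Theorem 2.* Fix a small $\gamma$. Constants $c_\gamma,C_\gamma$ may depend on $\gamma$ and $D$. Let $h$ be the largest power of $r$ with $h\le(\ln N)/9$. Pack $V$ with at least $c_\gamma N/\ln N$ copies of the filter from Lemma 5, aligned to a grid.

For a Pauli string $z$ and a sign, define $\mathcal E_{z,\pm}$ as follows. Apply $z$ in the first idle layer and run the filters. Flip every signal if the sign is negative. Finally, let the signals idle while the other qubits undergo the erasure stage below.

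*Erasure with unitary gates.* Tile $V$ by boxes with sides between $L_*$ and $2L_*$, so that each contains at most one signal, at a corner. The other qubits of a box form a connected set of size $n\ge L_*^D/2$. On this set, run through all $n$-qubit Clifford unitaries. For each, apply it, idle, and undo it. Use equal durations for all of them, with half of the layers spent in the idle stages.

A uniformly random Clifford maps a nontrivial Pauli string to one of mean weight at least $3n/4$. Repeating the cycle for $T'$ layers therefore gives a Pauli channel whose nontrivial eigenvalues are at most $e^{-3\gamma nT'/8}$ in absolute value.

Choose $T'$ to be a multiple of all cycle lengths, with $h/\gamma\le T'\le h/\gamma+C_\gamma$. By (1), each box is then erased, apart from its signal, up to diamond error
$$
4^ne^{-3hL_*^D/16}\le C_\gamma e^{-h\Lambda}.
$$
All the circuits $\mathcal E_{z,\pm}$ have the same depth, which exceeds $\ell$ for large $N$.

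*The two signs are far apart.* On input $z|0^N\rangle$, the signals are independent. Their bias has the chosen sign and magnitude at least $c_\gamma e^{-h/4-2h}\ge c_\gamma N^{-1/4}$. There are at least $c_\gamma N/\ln N$ signals, so a majority vote recovers the sign with probability tending to one. Thus $\|\mathcal E_{z,+}-\mathcal E_{z,-}\|_\diamond>1$ for large $N$.

*One use reveals little.* Let $\rho$ be any state of the input and a memory, and choose $z$ uniformly and independently of $\rho$. Replace the erasure stage by exact erasure, at a cost of $C_\gamma Ne^{-h\Lambda}$. Then replace the filters one at a time by complete erasure. Each replacement changes the output in trace norm by at most
$$
\sum_{P=X,Y,Z}\|zO_Pz\,\rho\|_1\le\sum_{P=X,Y,Z}\sqrt{\operatorname{Tr}[zO_P^2z\,\rho]}.
$$
Averaging over $z$ turns $zO_P^2z$ into $\|O_P\|_2^2I$. By Jensen's inequality, the mean of this bound is at most $3e^{-h\Lambda}$. Therefore
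$$
\mathbb E_z\big\|((\mathcal E_{z,\pm}-\Delta_V)\otimes\mathrm{id})(\rho)\big\|_1\le C_\gamma Ne^{-h\Lambda}. \tag{16}
$$

*Many uses.* Consider a protocol with $M$ uses. Interpolate between $\mathcal E_{z,\pm}$ and $\Delta_V$ by answering the first $i$ queries with $\Delta_V$, for $i=0,\dots,M$. The state entering the query at which two consecutive interpolations differ is independent of $z$, so (16) applies. The final states for the two signs thus differ in trace norm by at most $2MC_\gamma Ne^{-h\Lambda}$, on average over $z$.

For each fixed $z$, a successful learner's output identifies the sign with probability at least $2/3$. The same trace norm must therefore be at least $2/3$. Since $h>(\ln N)/(9r)$,
$$
M\ge c_\gamma N^{\Lambda/(9r)-1}.
$$
The lower bound on $\Lambda$ in Lemma 5 gives the theorem for small $\gamma$ and large $N$. ∎

## V. Conclusion

The random local experiment used in tensor network based QPT suffices to reconstruct noisy lattice circuits of every depth, in diamond norm and in polynomial time. No likelihood optimisation or contraction of the full network is needed to produce the estimate. In two or more dimensions the optimal exponent is $\gamma^{-D}$ up to logarithmic factors, so adaptivity and quantum memory cannot substantially improve it.

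The results are asymptotic. The exponent is large at realistic noise rates, and we claim no numerical improvement on the seven-qubit experiment of [2]. The output is close to a channel but, unlike an LPDO, need not be completely positive. Extracting global quantities from it may still require an expensive contraction. We do not treat strongly non-unital noise, which can sustain long computations [19], and the optimal exponent on a chain remains open.

## References

[1] G. Torlai, C. J. Wood, A. Acharya, G. Carleo, J. Carrasquilla and L. Aolita, Nat. Commun. **14**, 2858 (2023).

[2] A. Dang, G. A. L. White, L. C. L. Hollenberg and C. D. Hill, *Process tomography on a 7-qubit quantum processor via tensor network contraction path finding*, arXiv:2112.06364.

[3] H.-Y. Huang, Y. Liu, M. Broughton, I. Kim, A. Anshu, Z. Landau and J. R. McClean, *Learning shallow quantum circuits*, STOC 2024.

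[4] Z. Liu and D. S. Wild, *Efficiently learning global quantum channels with local tomography*, arXiv:2603.07037.

[5] F. Hu et al., *Learning and generating mixed states prepared by shallow channel circuits*, arXiv:2604.01197.

[6] *Absence and presence of noise-robust quantum learning advantage*, arXiv:2612.11662.

[7] C. Li et al., *Efficient noisy quantum state and process tomography*, arXiv:2603.01521.

[8] J. Nelson, J. Rajakumar, C. Yin, Y. F. Zhang and M. J. Gullans, *A polynomial-time classical sampler for noisy quantum circuits from statistical mechanics*, arXiv:2610.00548.

[9] J. Nelson, J. Rajakumar and M. J. Gullans, *Limitations of noisy geometrically local quantum circuits*, arXiv:2510.06346.

[10] D. Aharonov, M. Ben-Or, R. Impagliazzo and N. Nisan, *Limitations of noisy reversible computation*, arXiv:quant-ph/9611028.

[11] D. Ruelle, *Statistical Mechanics: Rigorous Results* (Benjamin, 1969), Ch. 4.

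[12] P. Arrighi, V. Nesme and R. Werner, J. Comput. Syst. Sci. **77**, 372 (2011).

[13] J. von Neumann, in *Automata Studies* (Princeton University Press, 1956), p. 43.

[14] C. H. Bennett, E. Bernstein, G. Brassard and U. Vazirani, SIAM J. Comput. **26**, 1510 (1997).

[15] J. Watrous, *The Theory of Quantum Information* (Cambridge University Press, 2018).

[16] J. Kunjummen, M. C. Tran, D. Carney and J. M. Taylor, Phys. Rev. A **107**, 042403 (2023); R. Levy, D. Luo and B. K. Clark, Phys. Rev. Research **6**, 013029 (2024).

[17] C. Borgs, J. Chayes, J. Kahn and L. Lovász, Random Struct. Algorithms **42**, 1 (2013).

[18] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems* (Cambridge University Press, 2017). The convergence criterion is due to R. Kotecký and D. Preiss, Commun. Math. Phys. **103**, 491 (1986).

[19] M. Ben-Or, D. Gottesman and A. Hassidim, *Quantum refrigerator*, arXiv:1301.1995.
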